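\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{defin}{Definition}[section]
\newtheorem{theorem}[defin]{Theorem}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{proposition}[defin]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[defin]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\de}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title[The Walpole bounds are not optimal]{The Walpole bounds in planar elasticity are not optimal}
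\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hashin--Shtrikman--Walpole bounds on the shear modulus of a planar composite of two isotropic elastic materials are never optimal when the materials are not well ordered. We also prove that, for any two materials with different bulk moduli and different shear moduli, no sequence of composites approaches the Walpole points, so that the Cherkaev--Gibiansky bounds are not sharp. The results hold for all microstructures, at every volume fraction and every finite contrast. They follow from a compactness theorem for maps into $\CC^2$ whose differentials almost take values in complex lines, which is proved by means of holomorphic chains.
\end{abstract}
\maketitle

{\small
\noindent{\bf Keywords:} homogenization, $G$-closure, optimal bounds, compensated compactness, holomorphic chains.

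\smallskip
\noindent{\bf 2020 Mathematics Subject Classification:} Primary 74Q20; Secondary 35B27, 49J45, 32C30.
}

\tableofcontents

\section{Introduction}

Homogenization replaces a fine mixture of materials by a single effective material, whose energy density is given by a cell problem. Cell formulas are available for fields subject to a general constant-rank constraint $\cA u=0$: see \cite{BFL} for growth $p>1$, and the work of J.~Matias, M.~Morandotti, and P.~M.~Santos \cite{MMS} for linear growth. Such a formula computes the effective energy of a given microstructure. The $G$-closure problem asks which effective energies arise when the constituents and their proportions are fixed and the microstructure is arbitrary (see \cite{A,M02}).

The model case is a mixture of two isotropic, linearly elastic materials with bulk moduli $\kappa_1,\kappa_2$ and shear moduli $\mu_1,\mu_2$. The materials are \emph{well ordered} if $(\kappa_1-\kappa_2)(\mu_1-\mu_2)\geq0$. Under this assumption Z.~Hashin and S.~Shtrikman \cite{HS,H} bounded the effective moduli, and their bounds on the shear modulus are optimal, as proved by G.~Francfort and F.~Murat \cite{FM} (see \cite{M02} for independent constructions). In 1966 L.~J.~Walpole \cite{W66} (see also \cite{W69}) extended the bounds to materials that are not well ordered. In three dimensions his shear bounds were improved by G.~W.~Milton and N.~Phan-Thien \cite{MPT}, by means of an algebraic inequality between two geometric parameters (see also \cite{BM}). That inequality is not available in the plane.

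For planar composites, optimal bounds on the energy of a single load are known for either ordering \cite{AK}, but the shear modulus of an isotropic composite involves two loads. A.~Cherkaev and L.~Gibiansky \cite{CG} used the translation method to confine the pair of effective moduli to a curvilinear quadrilateral. Two of its corners are attained by laminates. The other two are the \emph{Walpole points}, and for materials that are not well ordered they lie on Walpole's bounds. The three-point bounds of \cite{M82,GT} do not exclude them, and the composites found by O.~Sigmund \cite{S} come very close to one of them. The degenerate case of a void or rigid phase is treated in the recent preprint \cite{B}. To our knowledge, it has remained open whether the Walpole points are attainable and whether Walpole's planar bounds are optimal. In this work we show that the answer to both questions is negative.

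\smallskip
Let $Q:=(-\frac12,\frac12)^2$, and let $\av{\cdot}$ denote the average over $Q$. We consider $m\geq2$ isotropic tensors acting on symmetric $2\times2$ matrices,
$$
C_iE=\kappa_i(\tr E)I+2\mu_i\big(E-\tfrac12(\tr E)I\big),\qquad \kappa_i,\mu_i\in(0,+\infty),
$$
and volume fractions $\theta=(\theta_1,\dots,\theta_m)$ with $\theta_i>0$ and $\sum_i\theta_i=1$. A \emph{microstructure} is a partition of $\R^2$ into $Q$-periodic measurable sets $\Omega_i$ with $|\Omega_i\cap Q|=\theta_i$. We let $C(x),\kappa(x),\mu(x)$ be equal to $C_i,\kappa_i,\mu_i$ on $\Omega_i$. For $\cA=\Div$ and $f(x,\sigma)=C(x)^{-1}\sigma:\sigma$, the cell formula defines the effective tensor $C_{\hom}$:
\begin{equation}\label{cell}
C_{\hom}^{-1}E:E=\min\big\{\av{C^{-1}\sigma:\sigma}:\ \sigma\in L^2_{Q-\mathrm{per}}(\R^2;\R^{2\times2}_{\mathrm{sym}}),\ \Div\sigma=0,\ \av\sigma=E\big\}.
\end{equation}
Let $\cG_\theta$ be the closure of the set of these tensors. By the local character of the $G$-closure (see \cite{A}), it also contains the effective tensors of all non-periodic mixtures with proportions $\theta$.

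We do not require the composite to be isotropic. For $C_*\in\cG_\theta$, the Voigt and Reuss averages of the shear modulus are
$$
\mu_V(C_*):=\frac18\sum_{l=1}^2C_*E_l:E_l,\qquad
\frac1{\mu_R(C_*)}:=\frac12\sum_{l=1}^2C_*^{-1}E_l:E_l,
$$
where $E_1=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $E_2=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. One has $\mu_R\leq\mu_V$, and both equal the shear modulus if $C_*$ is isotropic. For $a=(a_1,\dots,a_m)$ with positive entries and $y>0$, set
\begin{equation}\label{H}
H(a;y):=\Big(\sum_{i=1}^m\frac{\theta_i}{a_i+y}\Big)^{-1}-y.
\end{equation}
This is strictly increasing in $y$ unless all the $a_i$ coincide. Walpole's bounds are
\begin{equation}\label{walpole}
\mu^-:=H(\mu;y^-)\leq\mu_R(C_*)\leq\mu_V(C_*)\leq H(\mu;y^+)=:\mu^+,
\end{equation}
where
$$
\frac1{y^-}:=\frac2{\kappa_{\min}}+\frac1{\mu_{\min}},\qquad
\frac1{y^+}:=\frac2{\kappa_{\max}}+\frac1{\mu_{\max}}.
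$$
For $m=2$, the Walpole points are the two isotropic tensors with moduli
\begin{equation}\label{points}
\kappa_*=H(\kappa;\mu_i),\qquad
\mu_*=H\Big(\mu;\Big(\frac2{\kappa_i}+\frac1{\mu_l}\Big)^{-1}\Big),\qquad\{i,l\}=\{1,2\}.
\end{equation}

Our main result is the following.

\begin{theorem}\label{main}
Let $m=2$. There exists $c\in(0,1]$, depending only on $\theta$, such that the following hold.
\begin{itemize}
\item[(i)] If $(\kappa_1-\kappa_2)(\mu_1-\mu_2)<0$, then every $C_*\in\cG_\theta$ satisfies
\begin{align*}
\mu_R(C_*)&\geq H\big(\mu;(1/y^--c\delta)^{-1}\big)>\mu^-,\\
\mu_V(C_*)&\leq H\big(\mu;(1/y^++c\delta)^{-1}\big)<\mu^+,
\end{align*}
where $\delta:=\min\big\{2|\kappa_1-\kappa_2|/\kappa_{\max}^2,\ |\mu_1-\mu_2|/\mu_{\max}^2\big\}$.
\item[(ii)] If $\kappa_1\neq\kappa_2$ and $\mu_1\neq\mu_2$, then both Walpole points \eqref{points} have positive distance from $\cG_\theta$.
\end{itemize}
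\end{theorem}

Together with \cite{FM}, part (i) shows that each of the two bounds in \eqref{walpole} is optimal for a pair of materials if and only if the pair is well ordered. The constant $c$ is the one in the purely geometric inequality of Theorem \ref{geometric}. It is obtained by compactness and is not explicit.

The method also applies to any number of materials.

\begin{theorem}\label{multi}
Let $m\geq2$.
\begin{itemize}
\item[(i)] If $\kappa_1<\kappa_i$ for all $i\neq1$, $\mu_1>\mu_{\min}$, and $\mu_1\neq\mu^-$, then $\min_{\cG_\theta}\mu_R>\mu^-$.
\item[(ii)] If $\kappa_1>\kappa_i$ for all $i\neq1$, $\mu_1<\mu_{\max}$, and $\mu_1\neq\mu^+$, then $\max_{\cG_\theta}\mu_V<\mu^+$.
\end{itemize}
\end{theorem}

The conditions $\mu_1\neq\mu^\pm$ are automatic when $m=2$. When $m\geq3$ each excludes at most a hyperplane of volume fractions, on which we make no claim.

Let us describe the proof. A microstructure that almost attains a Walpole bound gives a map $F=(P,G):\CC\to\CC^2$ for which $\de P\wedge\de G$ is almost zero. This form is weakly continuous, in the sense of compensated compactness \cite{T}, but that alone gives no contradiction. We use its geometric meaning. If the form vanishes, the image of $F$, counted with orientation, is a sum of complex curves, by a theorem of R.~Harvey and B.~Shiffman \cite{HaS}. The map may fold, so sheets of opposite orientation may cancel and be invisible in this sum. We show that such sheets lie in complex lines, and then that they cannot be attached to the visible sheet. This yields a Liouville theorem for exact solutions. A stopping-time argument transfers it to approximate solutions, however many length scales they involve.

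In Section \ref{prelim} we collect the tools and the bounds given by trial fields. Section \ref{proofs} contains the Liouville theorem, the compactness theorem, and the proofs of Theorems \ref{main} and \ref{multi}.

\section{Preliminaries}\label{prelim}

We identify $\R^2$ with $\CC$ and write $\partial=\frac12(\partial_1-i\partial_2)$ and $\db=\frac12(\partial_1+i\partial_2)$. Points of $\CC^2$ are denoted by $(p,g)$. A vector $A\in\CC^2$ is identified with the linear map $z\mapsto Az$, and linear maps carry the operator norm. The letter $K$ denotes constants that may change from line to line.

\subsection{Remarks on measure theory}

Let $\cM h(x):=\sup_{r>0}\fint_{B(x,r)}|h|$ be the maximal function. For $Q$-periodic $h$,
\begin{equation}\label{weak}
|\{\cM h>t\}\cap Q|\leq \frac Kt\av{|h|}\qquad\text{for all }t>0.
\end{equation}

A map $F\in W^{1,4}_{\mathrm{loc}}(\R^2;\R^d)$ is identified with its continuous representative. It is differentiable almost everywhere, it maps null sets to $\cH^2$-null sets, and it satisfies the area formula (see \cite{EG,MM}). In particular, images of bounded sets have finite $\cH^2$ measure. Moreover, given a null set $N\subset\R^2$, for $\cH^2$-almost every $w\in\R^d$ all points of $F^{-1}(w)$ lie outside $N$ and are points of differentiability at which $DF$ has rank two. We also recall that the gradient of a Sobolev function vanishes almost everywhere on each level set.

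If $u$ is a real, absolutely continuous function on a closed polygon $\gamma$, then
\begin{equation}\label{banach}
\int_\R\#\{x\in\gamma:u(x)=t\}\,\de t=\int_\gamma|u'|<+\infty.
\end{equation}

\subsection{Remarks on holomorphic chains}

We refer to \cite{F} for currents and to \cite{Ch} for analytic sets. An \emph{analytic curve} in an open set $U\subset\CC^2$ is a relatively closed complex analytic subset of pure dimension one. Its singular points are isolated, and if it is irreducible then its regular points form a connected Riemann surface. A \emph{holomorphic chain} in $U$ is a locally finite sum $\sum_km_k[V_k]$. Here the $V_k$ are distinct irreducible analytic curves in $U$, called the components of the chain, $m_k\in\Z\setminus\{0\}$, and $[V_k]$ denotes integration over $V_k$ with its complex orientation.

\begin{theorem}[Harvey--Shiffman \cite{HaS}]\label{HSthm}
Let $T$ be a two-dimensional, locally rectifiable current with integer multiplicity in an open set $U\subset\CC^2$. Assume that $\partial T=0$ in $U$, that $T$ vanishes on forms of type $(2,0)$ and $(0,2)$, and that $\cH^3(\supp T)=0$. Then $T$ is a holomorphic chain in $U$.
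\end{theorem}

No positivity is assumed in this theorem. For $F=(P,G)\in W^{1,4}_{\mathrm{loc}}(\CC;\CC^2)$ we define
\begin{equation}\label{J}
J(F):=\partial P\,\db G-\db P\,\partial G,\qquad\text{so that}\qquad J(F)\,\de z\wedge\de\bar z=\de P\wedge\de G=\de(P\,\de G).
\end{equation}
By the last expression, $J(F_j)\to J(F)$ in the sense of distributions whenever $F_j\to F$ locally uniformly and weakly in $W^{1,4}_{\mathrm{loc}}$.

By Fubini's theorem, a suitable sequence of mollifications of $F$ converges to $F$ in $W^{1,4}_{\mathrm{loc}}$ along almost every horizontal and vertical line, and on these lines the derivative of $F$ is the corresponding partial derivative. An open rectangle is \emph{admissible} if its sides lie on such lines. For an admissible rectangle $R$ we define the current
$$
T_R(\omega):=\int_RF^*\omega .
$$
Stokes' theorem for the mollified maps gives, in the limit,
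\begin{equation}\label{stokes}
\partial T_R(\psi)=\int_{\partial R}F^*\psi\qquad\text{for every smooth $1$-form }\psi.
\end{equation}
If $F$ is proper, $T_\CC$ is defined in the same way, and $\partial T_\CC=0$ by \eqref{stokes} applied to large rectangles.

\begin{lemma}\label{chain}
Let $F\in W^{1,4}_{\mathrm{loc}}(\CC;\CC^2)$ be proper and satisfy $J(F)=0$. Then $T_\CC$ is a holomorphic chain in $\CC^2$, and $T_R$ is a holomorphic chain in $\CC^2\setminus F(\partial R)$ for every admissible $R$.

Moreover, let $V$ be an analytic curve in some open subset of $\CC^2$. For $\cH^2$-almost every $w\in V$, the map $DF(x)$ is an isomorphism onto the tangent line of $V$ at $w$ for each $x\in F^{-1}(w)$, and the multiplicity of $T_\CC$ at $w$ is
\begin{equation}\label{mult}
\sum_{x\in F^{-1}(w)}s(x),
\end{equation}
where $s(x)=1$ if this isomorphism preserves orientation and $s(x)=-1$ otherwise.
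\end{lemma}

\begin{proof}
By the area formula the currents are locally rectifiable with integer multiplicity. Their supports lie in the closed set $F(\CC)$, which has locally finite $\cH^2$ measure. They vanish on forms of type $(2,0)$ and $(0,2)$, because $F^*(\de p\wedge\de g)=0$. Hence Theorem \ref{HSthm} applies.

Near a regular point, $V=\{h=0\}$ with $h$ holomorphic and $\de h\neq0$. Since $D(h\circ F)=0$ almost everywhere on $\{h\circ F=0\}$, the range of $DF$ is tangent to $V$ at almost every point of this set. The remaining assertions follow from the area formula.
\end{proof}

\subsection{Other remarks}

We need the following topological fact.

\begin{lemma}\label{topology}
Let $\Sigma\subset\CC^2$ be a compact set covered by countably many pairwise disjoint closed sets $\Sigma_k$. Let $r>0$, and assume that for each $k$ there is $p_k\in\CC$ with $|p-p_k|<r$ on $\Sigma_k$. Then there exists $\varphi\in C_c^\infty(\CC^2;\CC)$ such that $\de\varphi=0$ in a neighborhood of $\Sigma$ and $|\varphi-p|<r$ on $\Sigma$.
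\end{lemma}

\begin{proof}
By Sierpi\'nski's theorem, if a compact connected Hausdorff space is a countable union of pairwise disjoint closed sets, then at most one of them is nonempty \cite[Section 6.1]{E}. Thus each connected component of $\Sigma$ lies in a single $\Sigma_k$. In a compact Hausdorff space, a component is the intersection of the open and closed sets containing it \cite[Section 6.1]{E}. So each component has a relatively open and closed neighborhood in $\Sigma$ on which $|p-p_k|<r$ for some $k$. Passing to a finite subcover and taking differences, we split $\Sigma$ into finitely many disjoint compact sets with this property. We choose $\varphi$ equal to the corresponding constant $p_k$ near each of them.
\end{proof}

The periodic \emph{Beurling transform} $S$ is defined on Fourier coefficients by
$$
\widehat{Sq}(0)=0,\qquad \widehat{Sq}(\xi)=\bar n^2\,\widehat q(\xi),\qquad n:=\frac{\xi}{|\xi|},\quad \xi\in(\Z+i\Z)\setminus\{0\}.
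$$
It satisfies $S\db=\partial$ on periodic functions. It is unitary on the functions of mean zero in $L^2(Q)$, and it is bounded on $L^4(Q)$ by the Calder\'on--Zygmund theorem. If $q$ is real, then $\overline{Sq}=S^{-1}(q-\av q)$ and
\begin{equation}\label{isometry}
\av{|Sq|^2}=\av{|S^2q|^2}=\av{(q-\av q)^2}.
\end{equation}

\subsection{Preliminary results}

The estimates in this subsection are classical (see \cite{M82,GT,M02}). We include the proofs because we need them without any assumption of isotropy.

Let $\mathcal Q$ be the set of real functions $q$ that take a constant value $q_i$ on each $\Omega_i$ and satisfy $\av q=1$. Regarding $a$ as the function equal to $a_i$ on $\Omega_i$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{Hmin}
H(a;y)=\min_{q\in\mathcal Q}\big\{\av{aq^2}+y\av{(q-1)^2}\big\},\qquad\text{attained at}\quad q_i=\frac{H(a;y)+y}{a_i+y}.
\end{equation}
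This shows the monotonicity in $y$ stated after \eqref{H}. A direct computation also gives
\begin{equation}\label{Hdual}
H(1/a;1/y)=1/H(a;y).
\end{equation}
We set $\kappa_V(C_*):=\frac14C_*I:I$ and $1/\kappa_R(C_*):=C_*^{-1}I:I$. Both $\kappa_V$ and $\kappa_R$ equal the bulk modulus if $C_*$ is isotropic.

\begin{lemma}\label{trial}
For every microstructure, every $q\in\mathcal Q$, and every $s\in\R$, the tensor $C_{\hom}$ satisfies
\begin{align}
\frac1{\mu_R}&\leq\Big\langle\frac{q^2}\mu+\frac{2|Sq|^2}\kappa+\frac{|S^2q|^2}\mu\Big\rangle,\label{muR}\\
\mu_V&\leq\Big\langle\mu q^2+\frac{s^2}2\kappa|Sq|^2+(1-s)^2\mu|S^2q|^2\Big\rangle,\label{muV}\\
\frac1{\kappa_R}&\leq\Big\langle\frac{q^2}\kappa+\frac{|Sq|^2}\mu\Big\rangle,\qquad\qquad
\kappa_V\leq\av{\kappa q^2+\mu|Sq|^2}.\label{kap}
\end{align}
\end{lemma}

\begin{proof}
Besides \eqref{cell} we use its dual form: $C_{\hom}E:E$ is the minimum of $\av{Ce:e}$ over periodic symmetrized gradients $e$ with mean $E$. Separating real and imaginary parts, both principles extend to complex fields.

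We write a complex symmetric matrix $M$ as $[t,t_+,t_-]$, where $t=\frac12\tr M$ and $t_\pm=\frac12(M_{11}-M_{22})\pm iM_{12}$. Then
$$
CM:\overline M=4\kappa|t|^2+2\mu(|t_+|^2+|t_-|^2),\qquad
C^{-1}M:\overline M=\frac{|t|^2}\kappa+\frac{|t_+|^2+|t_-|^2}{2\mu}.
$$
A periodic field is divergence free if its Fourier coefficient at each $\xi\neq0$ is a multiple of $2n^\perp\otimes n^\perp=[1,-n^2,-\bar n^2]$. It is a symmetrized gradient if this coefficient is orthogonal to $n^\perp\otimes n^\perp$, that is, if $2t=\bar n^2t_++n^2t_-$. Therefore
$$
[-Sq,\,q,\,S^2q]\qquad\text{and}\qquad[q,\,-\overline{Sq},\,-Sq]
$$
are divergence free, while
$$
[\tfrac s2Sq,\,q,\,(s-1)S^2q]\qquad\text{and}\qquad[q,\,\overline{Sq},\,Sq]
$$
are symmetrized gradients. In each pair, the first field has mean $[0,1,0]=\frac12(E_1-iE_2)$ and the second has mean $I$. Inserting the four fields into the variational principles gives the four inequalities.
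\end{proof}

Now let $m=2$, and let $\chi$ be the characteristic function of $\Omega_1$. We define
\begin{equation}\label{zetaeta}
\zeta:=\frac{\av{\chi|S\chi|^2}}{\theta_1\theta_2},\qquad\eta:=\frac{\av{\chi|S^2\chi|^2}}{\theta_1\theta_2}.
\end{equation}
By \eqref{isometry}, both numbers lie in $[0,1]$. For geometrically isotropic microstructures they are the three-point parameters of Milton \cite{M82}. We write $\av a_t:=ta_1+(1-t)a_2$.

\begin{proposition}[Three-point bounds]\label{three}
If $m=2$, the tensor $C_{\hom}$ satisfies
\begin{gather}
H\big(\kappa;\av{1/\mu}_\zeta^{-1}\big)\leq\kappa_R,\qquad\kappa_V\leq H\big(\kappa;\av\mu_\zeta\big),\label{3k}\\
H\big(\mu;(2\av{1/\kappa}_\zeta+\av{1/\mu}_\eta)^{-1}\big)\leq\mu_R,\qquad
\mu_V\leq H\big(\mu;(2/\av\kappa_\zeta+1/\av\mu_\eta)^{-1}\big).\label{3m}
\end{gather}
\end{proposition}

\begin{proof}
Every $q\in\mathcal Q$ is an affine function of $\chi$. Hence $\av{a|Sq|^2}=\av a_\zeta\av{(q-1)^2}$ and $\av{a|S^2q|^2}=\av a_\eta\av{(q-1)^2}$. It remains to minimize over $q$ and $s$ in Lemma \ref{trial}, using \eqref{Hmin} and \eqref{Hdual}.
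\end{proof}

\section{Main result}\label{proofs}

In Subsections \ref{exact} and \ref{approx} we fix
\begin{equation}\label{A}
A=(\alpha,\beta)\in\CC^2\quad\text{with}\quad|\beta|<|\alpha|,\qquad\text{and we set}\quad\eps_0:=\tfrac14(|\alpha|-|\beta|).
\end{equation}

\subsection{Rigidity -- Exact solutions}\label{exact}

\begin{theorem}\label{liouville}
Let $F=(P,G)\in W^{1,4}_{\mathrm{loc}}(\CC;\CC^2)$ satisfy
\begin{equation}\label{system}
J(F)=0\qquad\text{and}\qquad\db G=\overline{\db P}\qquad\text{almost everywhere,}
\end{equation}
and assume that
\begin{equation}\label{close}
|F(z)-Az|\leq\eps_0\max\{1,|z|\}\qquad\text{for all }z\in\CC.
\end{equation}
Then $F(z)=F(0)+Bz$ for some $B\in\CC^2$.
\end{theorem}

\begin{proof}
By \eqref{close}, $P$ is a proper map of degree one. Thus $F$ is proper, and
\begin{equation}\label{cone}
F(\CC)\subset\{(p,g):|g|\leq\rho|p|+K\},\qquad\rho:=\frac{|\beta|+\eps_0}{|\alpha|-\eps_0}<1.
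\end{equation}
By \eqref{system}, at almost every point one of the following holds:
\begin{itemize}
\item[(a)] $\db P=\db G=0$, so that $DF$ is complex linear;
\item[(b)] $\db P\neq0$ and $\de G=\lambda\,\de P$, where $\lambda=\db G/\db P$ has modulus one.
\end{itemize}
We call a complex line \emph{neutral} if it has the form $\{g=\lambda p+b\}$ with $|\lambda|=1$.

\smallskip
\noindent\textbf{Step 1: cancellation occurs only on neutral lines.}
Let $V\subset F(\CC)$ be an irreducible analytic curve in some open subset of $\CC^2$, not contained in a neutral line. We claim that
\begin{equation}\label{positive}
T_\CC\text{ has positive multiplicity at $\cH^2$-almost every point of }V.
\end{equation}
First, the tangent line of $V$ is neutral only on an $\cH^2$-null set. This is clear if $p$ is constant on $V$. Otherwise $\de g/\de p$ is a meromorphic function on the connected Riemann surface of regular points. If it had modulus one on a set of positive area, it would be constant, and $V$ would lie in a neutral line.

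By Lemma \ref{chain}, it follows that for almost every $w\in V$ alternative (b) fails, and (a) holds, at every point of the nonempty set $F^{-1}(w)$. Complex linear isomorphisms preserve orientation, so all the terms in \eqref{mult} equal $1$. This proves \eqref{positive}.

\smallskip
\noindent\textbf{Step 2: the current $T_\CC$ is a line.}
By Lemma \ref{chain}, $T_\CC=\sum_km_k[V_k]$, where the $V_k\subset F(\CC)$ are irreducible analytic curves in $\CC^2$. If $V_k$ were contained in a neutral line, it would be the whole line, contradicting \eqref{cone}. Hence $m_k\geq1$ by \eqref{positive}.

By \eqref{cone}, the projection $p:V_k\to\CC$ is proper, so it is a branched covering of some degree $d_k\geq1$. For $h\in C_c^\infty(\CC)$ we evaluate $T_\CC$ on the form $\frac i2h(p)\,\de p\wedge\de\bar p$, whose support meets $F(\CC)$ in a compact set. Since $P$ has degree one, we obtain
$$
\sum_km_kd_k\int_\CC h=\int_\CC h(P)\det DP=\int_\CC h.
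$$
Thus there is exactly one component, and it has multiplicity one and degree one. It is therefore the graph of an entire function, which is affine by \eqref{cone}. We conclude that
\begin{equation}\label{line}
T_\CC=[\ell_0],\qquad\ell_0=\{g=\lambda_0p+b_0\}\subset F(\CC),\qquad|\lambda_0|\leq\rho.
\end{equation}
We set $v(p,g):=g-\lambda_0p-b_0$ and $W:=v\circ F$. Our aim is to show that $W\equiv0$.

\smallskip
\noindent\textbf{Step 3: a localized Stokes formula.}
We claim that
\begin{equation}\label{riesz}
\int_{\partial R}\mathbf 1_{\{W=0\}}\,\de P=0\qquad\text{for every admissible rectangle }R.
\end{equation}
Let $\Gamma:=F(\partial R)$. By Lemma \ref{chain}, $T_R$ is a holomorphic chain in $\CC^2\setminus\Gamma$, with at most countably many components. By \eqref{positive} and \eqref{line}, each of them lies either in $\ell_0$ or in a neutral line. Hence there are at most countably many distinct neutral lines $\ell_1,\ell_2,\dots$ such that
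\begin{equation}\label{support}
\supp T_R\subset\Gamma\cup\ell_0\cup\bigcup_{k\geq1}\ell_k.
\end{equation}
On $\ell_k$ we have $v=(\lambda_k-\lambda_0)(p-p_k)$ for some $p_k\in\CC$ and some $\lambda_k$ of modulus one. Consequently,
\begin{equation}\label{transversal}
|p-p_k|\leq\frac{|v|}{1-\rho}\qquad\text{on }\ell_k.
\end{equation}

Let $N(t):=\#\{x\in\partial R:|W(x)|=t\}$, which is integrable by \eqref{banach}. We call $t>0$ \emph{regular} if $N(t)<+\infty$ and no two of the lines $\ell_k$ meet at a point where $|v|=t$. There are only countably many intersection points, so almost every $t>0$ is regular. For regular $t$ consider the compact set
$$
\Sigma:=(\Gamma\cup\supp T_R)\cap\{|v|=t\}.
$$
By \eqref{support}, it is covered by the pairwise disjoint circles $\ell_k\cap\{|v|=t\}$, $k\geq1$, and by finitely many further points. By \eqref{transversal} and Lemma \ref{topology}, there is $\varphi\in C^\infty_c(\CC^2;\CC)$ such that
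\begin{equation}\label{phi}
\de\varphi=0\ \text{ near }\Sigma,\qquad|\varphi-p|\leq\frac{2t}{1-\rho}\ \text{ on }\Sigma.
\end{equation}

Let $O:=\{|v|<t\}$. Since $T_R$ and $\partial T_R$ have finite mass, we can define the current
$$
Z:=\partial(T_R\res O)-(\partial T_R)\res O.
$$
It vanishes in $O$, in $\{|v|>t\}$, and outside $\supp T_R$. Thus $\supp Z\subset\Sigma$, and $Z(\de\varphi)=0$ by \eqref{phi}. The boundary $\partial(T_R\res O)$ also vanishes on the exact form $\de\varphi$. Hence, by \eqref{stokes},
$$
\int_{\partial R\cap\{|W|<t\}}\de(\varphi\circ F)=0.
$$
The set $\partial R\cap\{|W|<t\}$ is either the whole of $\partial R$, or a union of at most $N(t)$ arcs whose endpoints are mapped by $F$ into $\Sigma$. In both cases \eqref{phi} gives
\begin{equation}\label{tN}
\bigg|\int_{\partial R\cap\{|W|<t\}}\de P\bigg|
=\bigg|\int_{\partial R\cap\{|W|<t\}}\de(P-\varphi\circ F)\bigg|\leq\frac{4tN(t)}{1-\rho}.
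\end{equation}
Since $N$ is integrable and $1/t$ is not integrable near $0$, there are regular values $t_j\to0$ with $t_jN(t_j)\to0$. Dominated convergence in \eqref{tN} proves \eqref{riesz}.

\smallskip
\noindent\textbf{Step 4: conclusion.}
Almost everywhere on $\{W=0\}$ we have $\de G=\lambda_0\,\de P$. As $|\db G|=|\db P|$ and $|\lambda_0|<1$, this forces $\db P=0$ there. Therefore
$$
\mathbf 1_{\{W=0\}}\,\de P=h\,\de z,\qquad\text{where}\quad h:=\mathbf 1_{\{W=0\}}\,\partial P\in L^4_{\mathrm{loc}}(\CC).
$$
By \eqref{riesz} and Fubini's theorem, the integral of $h\,\de z$ vanishes on the boundary of almost every translate of any rectangle with sides parallel to the axes. By Morera's theorem the mollifications of $h$ are holomorphic, so $h$ agrees almost everywhere with an entire function.

This function is not identically zero. Otherwise $DF$ would vanish almost everywhere on $\{W=0\}=F^{-1}(\ell_0)$, and the area formula and \eqref{line} would give $\cH^2(\ell_0)=0$. Hence $h\neq0$ almost everywhere, and so $W=0$ almost everywhere. It follows that $\db F=0$. Thus $F$ is entire, and it is affine by \eqref{close}.
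\end{proof}

\begin{remark}
The theorem is of a global nature, and it fails in $W^{1,r}_{\mathrm{loc}}$ for $r<2$. Let $P(z)=z$ for $|z|\geq1$, let $P(z)=z/|z|$ for $0<|z|<1$, and let $G=-\frac13P^{-3}$. This map solves \eqref{system}, is locally Lipschitz away from the origin, and belongs to $W^{1,r}_{\mathrm{loc}}$ for every $r<2$. After rescaling, it satisfies \eqref{close} with $A=(1,0)$.
\end{remark}

\subsection{Rigidity -- Approximate solutions}\label{approx}

By Theorem \ref{liouville}, an approximate solution cannot move away from $A$ within a bounded range of scales. We must also exclude a slow drift over a large number of scales. To do so we average $F$ at a variable radius, chosen by a stopping rule. Averaging at a variable radius is a standard device; see, for instance, \cite{SU}.

\begin{theorem}\label{compact}
Let $A$ be as in \eqref{A}, and let $F_j=(P_j,G_j)\in W^{1,4}_{\mathrm{loc}}(\CC;\CC^2)$ be such that $F_j(z)-Az$ is $Q$-periodic and
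$$
\sup_j\av{|DF_j|^4}<+\infty,\qquad\db G_j=\overline{\db P_j},\qquad\av{|J(F_j)|}\to0.
$$
Then $DF_j\to A$ strongly in $L^2(Q)$.
\end{theorem}

\begin{proof}
By the $L^4$ bound it suffices to prove convergence in measure. Fix $\eps\in(0,\eps_0]$ and $L>1$. The constants $K$ below do not depend on $j$, $\eps$, or $L$. Let $\omega_j:=\av{|J(F_j)|}^{1/2}+1/j$, and define the periodic sets
$$
U_j:=\{x\in\CC:\cM(|DF_j|^4)(x)\leq L,\ \cM(J(F_j))(x)\leq\omega_j\}.
$$
By \eqref{weak},
\begin{equation}\label{bad}
\limsup_{j\to\infty}|Q\setminus U_j|\leq K/L.
\end{equation}

\smallskip
\noindent\textbf{Step 1: the stopping radius.}
For $x\in\CC$ and $r>0$ we set
$$
F_j^{x,r}(z):=\frac{F_j(x+rz)-F_j(x)}r,\qquad d_j(x,r):=\max_{|z|\leq1}|F_j^{x,r}(z)-Az|,
$$
and
$$
\tau_j(x):=\sup\big(\{0\}\cup\{r>0:d_j(x,r)>\eps\}\big).
$$
For each $j$ the function $\tau_j$ is periodic, and it is bounded because $F_j(z)-Az$ is bounded. Since $d_j$ is continuous, $d_j(x,\tau_j(x))=\eps$ whenever $\tau_j(x)>0$. If $\tau_j(x)=0$ and $F_j$ is differentiable at $x$, then
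\begin{equation}\label{unstopped}
|DF_j(x)-A|\leq\eps.
\end{equation}

The following statement holds along any subsequence of indices.
\begin{itemize}
\item[($*$)] Let $x_j\in U_j$ and $r_j>0$, with $r_j\geq\tau_j(x_j)$. Then a subsequence of $F_j^{x_j,r_j}$ converges, locally uniformly and weakly in $W^{1,4}_{\mathrm{loc}}$, to a map $z\mapsto Bz$ with $B\in\CC^2$. If $r_j=\tau_j(x_j)$, then $|B-A|=\eps$.
\end{itemize}
Indeed, the rescaled maps vanish at the origin. On every ball centered at the origin, the average of $|DF_j^{x_j,r_j}|^4$ is at most $L$, and that of $|J(F_j^{x_j,r_j})|$ is at most $\omega_j$. Hence a subsequence converges in the stated sense, and by \eqref{J} the limit solves \eqref{system}. The limit satisfies \eqref{close}, because $d_j(x_j,r)\leq\eps$ for all $r\geq r_j$. So Theorem \ref{liouville} applies. The last assertion follows from uniform convergence on the unit disc.

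\smallskip
\noindent\textbf{Step 2: the averaged maps.}
Define
$$
\sigma_j(x):=\sup\big(\{0\}\cup\{\tau_j(a)-|x-a|:a\in U_j\}\big),\qquad
\widetilde F_j(x):=\fint_{B(0,1/2)}F_j(x+\sigma_j(x)z)\,\de\mathcal L^2(z).
$$
The function $\sigma_j$ is periodic and $1$-Lipschitz, and $\sigma_j\geq\tau_j$ on $U_j$. For $|z|\leq\frac12$, the maps $x\mapsto x+\sigma_j(x)z$ are uniformly bi-Lipschitz and commute with integer translations. Hence $\widetilde F_j(x)-Ax$ is periodic, $\av{|D\widetilde F_j|^4}\leq K$, and for all $x$ outside a null set $N_j$,
\begin{equation}\label{chainrule}
D\widetilde F_j(x)=\fint_{B(0,1/2)}DF_j(x+\sigma_j(x)z)\big(I+z\otimes\nabla\sigma_j(x)\big)\,\de\mathcal L^2(z).
\end{equation}
Since $|\nabla\sigma_j|\leq1$ and $z$ has mean zero on the ball, \eqref{chainrule} has the following consequence.
\begin{itemize}
\item[($**$)] If $x_j\notin N_j$, $\sigma_j(x_j)>0$, and $F_j^{x_j,\sigma_j(x_j)}$ converges weakly in $W^{1,4}_{\mathrm{loc}}$ to $z\mapsto Bz$, then $D\widetilde F_j(x_j)\to B$.
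\end{itemize}

We claim that
\begin{equation}\label{almosthol}
\|\db\widetilde F_j\|_{L^\infty(U_j)}\to0.
\end{equation}
On $U_j\cap\{\sigma_j>0\}$ this follows from ($*$) and ($**$), arguing by contradiction, because the limits $B$ are complex linear. At almost every point of $U_j\cap\{\sigma_j=0\}$ we have $\nabla\sigma_j=0$, hence $D\widetilde F_j=DF_j$, and \eqref{unstopped} holds. Since $|\db P_j|=|\db G_j|$, at almost every such point
$$
\omega_j\geq|J(F_j)|\geq(|\partial P_j|-|\partial G_j|)\,|\db P_j|\geq2\eps_0|\db P_j|.
$$
This proves \eqref{almosthol}.

By periodicity, $\av{|\partial\widetilde F_j-A|^2}=\av{|\db\widetilde F_j|^2}$. We estimate the right-hand side by \eqref{almosthol} on $U_j$, and by H\"older's inequality and \eqref{bad} on its complement. By Chebyshev's inequality, the sets $Y_j:=\{|\partial\widetilde F_j-A|>\eps/2\}$ then satisfy
\begin{equation}\label{Y}
\limsup_{j\to\infty}|Y_j\cap Q|\leq K\eps^{-2}L^{-1/2}.
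\end{equation}

\smallskip
\noindent\textbf{Step 3: the set $\{\sigma_j>0\}$ is small.}
We call a point $a\in U_j$ \emph{essential} if $0<\sigma_j(a)\leq2\tau_j(a)$. We claim that, for all large $j$ and all essential $a$,
\begin{equation}\label{half}
B(a,\tfrac12\tau_j(a))\setminus N_j\subset Y_j.
\end{equation}
If not, along a subsequence there are essential points $a_j$ and points $x_j\notin N_j\cup Y_j$ with $|x_j-a_j|<r_j/2$, where $r_j:=\tau_j(a_j)$. By ($*$) we may assume that $F_j^{a_j,r_j}$ converges to $z\mapsto Bz$, with $|B-A|=\eps$. Since $r_j\leq\sigma_j(a_j)\leq2r_j$, we have $\frac12r_j\leq\sigma_j(x_j)\leq\frac52r_j$. Thus $F_j^{x_j,\sigma_j(x_j)}$ is obtained from $F_j^{a_j,r_j}$ by a bounded translation and a rescaling by a factor in $[\frac12,\frac52]$, and it has the same linear limit. By ($**$), $\partial\widetilde F_j(x_j)\to B$. This contradicts $x_j\notin Y_j$, and \eqref{half} is proved.

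Now let $\sigma_j(x)>0$. Then $x\in B(a,\tau_j(a))$ for some $a\in U_j$. If $a$ is not essential, there is $a'\in U_j$ with $\tau_j(a')-|a-a'|>2\tau_j(a)$. The ball $B(a',\tau_j(a'))$ contains $B(a,\tau_j(a))$, and its radius is more than twice as large. Since $\tau_j$ is bounded, after finitely many replacements we may assume that $a$ is essential. For large $j$, the ball $B(x,\frac32\tau_j(a))$ contains the set in \eqref{half}, and therefore $\cM\mathbf 1_{Y_j}(x)\geq\frac19$. By \eqref{weak},
\begin{equation}\label{stopped}
|\{\sigma_j>0\}\cap Q|\leq K|Y_j\cap Q|\qquad\text{for all large }j.
\end{equation}

Finally, \eqref{unstopped} holds almost everywhere on $U_j\cap\{\sigma_j=0\}$. Combining \eqref{bad}, \eqref{Y}, and \eqref{stopped}, we obtain
$$
\limsup_{j\to\infty}|\{|DF_j-A|>\eps\}\cap Q|\leq KL^{-1}+K\eps^{-2}L^{-1/2}.
$$
We conclude by letting $L\to\infty$.
\end{proof}

\begin{remark}
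The theorem fails for $\alpha=\beta$, as shown by $P_j=G_j=\alpha z+j^{-1}\sin(2\pi j\operatorname{Re}z)$. This is the origin of the conditions $\mu_1\neq\mu^\pm$ in Theorem \ref{multi}.
\end{remark}

\subsection{A geometric inequality}

We apply Theorem \ref{compact} through the following statement.

\begin{proposition}\label{key}
Let $u_j$ be real, $Q$-periodic, uniformly bounded measurable functions with the same mean $\alpha\neq0$. Let $D_j\subset Q$ be measurable sets such that $u_j=0$ on $D_j$, and assume that
\begin{equation}\label{separate}
\int_{Q\setminus D_j}|Su_j|^2+\int_{D_j}|S^2u_j|^2\to0.
\end{equation}
Then $u_j\to\alpha$ in $L^2(Q)$.
\end{proposition}

\begin{proof}
By Fourier series, there exist $P_j$ and $G_j$ such that $P_j(z)-\alpha z$ and $G_j$ are periodic, $\partial P_j=u_j$, and $\db G_j=Su_j$. Then
$$
\db P_j=\overline{Su_j},\qquad\partial G_j=S^2u_j.
$$
So $F_j=(P_j,G_j)$ satisfies $\db G_j=\overline{\db P_j}$, and $DF_j$ is bounded in $L^4(Q)$. Moreover,
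$$
J(F_j)=u_j\,Su_j-\overline{Su_j}\,S^2u_j.
$$
On $Q\setminus D_j$, each term has a factor of modulus $|Su_j|$. On $D_j$ the first term vanishes and the second has the factor $S^2u_j$. Hence $\av{|J(F_j)|}\to0$, by \eqref{separate} and the Cauchy--Schwarz inequality. Theorem \ref{compact} with $A=(\alpha,0)$ gives $u_j=\partial P_j\to\alpha$ in $L^2(Q)$.
\end{proof}

\begin{theorem}\label{geometric}
Let $m=2$. There exists $c\in(0,1]$, depending only on $\theta$, such that the parameters \eqref{zetaeta} of every microstructure satisfy
\begin{equation}\label{gap}
|\zeta-\eta|\leq1-c.
\end{equation}
\end{theorem}

\begin{proof}
Otherwise there are microstructures $\chi_j$ whose parameters converge to $(0,1)$ or to $(1,0)$. Exchanging the phases replaces $(\zeta,\eta)$ by $(1-\zeta,1-\eta)$, so we may assume that the limit is $(0,1)$. By \eqref{isometry}, this means that \eqref{separate} holds with $u_j=\chi_j$ and $D_j=Q\cap\{\chi_j=0\}$. Proposition \ref{key} gives $\chi_j\to\theta_1$ in $L^2(Q)$. This is impossible, since $\av{(\chi_j-\theta_1)^2}=\theta_1\theta_2$.
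\end{proof}

\subsection{Lower and upper bounds -- Two phases}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c$ be given by Theorem \ref{geometric}, and let $C_*\in\cG_\theta$. Passing to the limit along a sequence of microstructures, we find $\zeta,\eta\in[0,1]$ for which \eqref{3k}, \eqref{3m}, and \eqref{gap} hold for $C_*$.

(i) We may assume that $\kappa_1>\kappa_2$ and $\mu_1<\mu_2$. Then
\begin{align*}
2\av{1/\kappa}_\zeta+\av{1/\mu}_\eta
&=\frac1{y^-}-2\zeta\,\frac{\kappa_1-\kappa_2}{\kappa_1\kappa_2}-(1-\eta)\frac{\mu_2-\mu_1}{\mu_1\mu_2}\\
&\leq\frac1{y^-}-\delta(1+\zeta-\eta)\leq\frac1{y^-}-c\delta.
\end{align*}
In particular, the last number is positive. By the convexity of $t\mapsto1/t$,
\begin{align*}
\frac2{\av\kappa_\zeta}+\frac1{\av\mu_\eta}
&\geq\frac1{y^+}+2(1-\zeta)\frac{\kappa_1-\kappa_2}{\kappa_1^2}+\eta\,\frac{\mu_2-\mu_1}{\mu_2^2}\\
&\geq\frac1{y^+}+\delta(1-\zeta+\eta)\geq\frac1{y^+}+c\delta.
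\end{align*}
The assertion follows from \eqref{3m} and the strict monotonicity of $H(\mu;\cdot)$.

(ii) Since $\cG_\theta$ is closed, it suffices to show that $C_*$ is not a Walpole point. Suppose that it is. By symmetry we may assume that \eqref{points} holds with $i=2$ and $l=1$. Since $H(\kappa;\cdot)$ is strictly increasing, \eqref{3k} gives
$$
\av{1/\mu}_\zeta^{-1}\leq\mu_2\leq\av\mu_\zeta.
$$
If $\zeta>0$, the first inequality fails when $\mu_1>\mu_2$, and the second fails when $\mu_1<\mu_2$. Hence $\zeta=0$. Now \eqref{3m} and the strict monotonicity of $H(\mu;\cdot)$ give
$$
\av{1/\mu}_\eta^{-1}\leq\mu_1\leq\av\mu_\eta,
$$
and in the same way we obtain $\eta=1$. This contradicts \eqref{gap}.
\end{proof}

\subsection{Lower and upper bounds -- Several phases}

\begin{proof}[Proof of Theorem \ref{multi}]
(i) Let $q_1,\dots,q_m$ be the values of the minimizer in \eqref{Hmin} for $a=1/\mu$ and $y=1/y^-$. By \eqref{Hdual} the minimum is $1/\mu^-$, and
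$$
q_i=\frac{1/\mu^-+1/y^-}{1/\mu_i+1/y^-}.
$$
These numbers do not depend on the microstructure. They are not all equal, because $\mu_1>\mu_{\min}$, and $q_1\neq1$, because $\mu_1\neq\mu^-$. By \eqref{muR} and \eqref{isometry}, every microstructure satisfies
\begin{equation}\label{defect}
\frac1{\mu_R}\leq\frac1{\mu^-}-\Big\langle2\Big(\frac1{\kappa_{\min}}-\frac1\kappa\Big)|Sq|^2+\Big(\frac1{\mu_{\min}}-\frac1\mu\Big)|S^2q|^2\Big\rangle.
\end{equation}
Both weights in \eqref{defect} are nonnegative. The first is positive outside $\Omega_1$, and the second is positive on $\Omega_1$.

Suppose that $\mu_R\to\mu^-$ along a sequence of microstructures. Let $u_j$ be the function $q-q_1$ of the $j$-th microstructure, and let $D_j$ be the part of $Q$ occupied by its first phase. Then $\av{u_j}=1-q_1\neq0$, and \eqref{defect} implies \eqref{separate}. By Proposition \ref{key}, the variance of $u_j$ tends to zero. But this variance equals $\sum_i\theta_i(q_i-1)^2>0$ for every $j$, a contradiction. Since $\cG_\theta$ is compact and $\mu_R\geq\mu^-$ by \eqref{defect}, assertion (i) follows.

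(ii) We take $q_i=(\mu^++y^+)/(\mu_i+y^+)$ and $s=2\mu_{\max}/(\kappa_{\max}+2\mu_{\max})\in(0,1)$, so that $\frac12s^2\kappa_{\max}+(1-s)^2\mu_{\max}=y^+$. Then \eqref{muV}, \eqref{isometry}, and \eqref{Hmin} give
$$
\mu_V\leq\mu^+-\Big\langle\frac{s^2}2(\kappa_{\max}-\kappa)|Sq|^2+(1-s)^2(\mu_{\max}-\mu)|S^2q|^2\Big\rangle.
$$
Again the $q_i$ are not all equal, $q_1\neq1$, the first weight is positive outside $\Omega_1$, and the second is positive on $\Omega_1$. We conclude as in (i).
\end{proof}

\begin{remark}
The constant in \eqref{gap} must depend on $\theta$. Consider the rank-two laminate in which layers of phase $2$, normal to $e_1$, alternate with a much finer laminate, normal to $e_2$, containing a fraction $t=(1+\theta_1)/2$ of phase $1$. The symbol of $S$ equals $1$ in the direction $e_1$ and $-1$ in the direction $e_2$. In the limit of separated scales, $S\chi=(t-\theta_1)-(1-t)=0$ in phase $1$, and $S^2\chi=\chi-\theta_1$ everywhere. Thus $\zeta=0$ and $\eta=1-\theta_1$. Exchanging the phases, we see that $c\leq\min\{\theta_1,\theta_2\}$. The best value of $c$, and the optimal bounds that should replace \eqref{walpole}, remain to be determined.
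\end{remark}

\end{document}
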